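# The horizontal distribution of the zeros of ζ^(k): Soundararajan's tightness conjecture and the k/a law

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $k\ge1$. We prove unconditionally that, as $T\to\infty$, the proportion of zeros of $\zeta^{(k)}$ up to height $T$ lying to the right of $\frac12+\frac a{\log T}$ is $k/a+O(a^{-3/2+\varepsilon})$. For $k=1$ this proves Soundararajan's 1998 conjecture that $m(a)\to1$, at the rate that Mezzadri predicted from random matrix theory. It also removes the factor $\log\log T$ from the 1974 clustering theorem of Levinson and Montgomery. The same argument solves the corresponding problem for the circular unitary ensemble. Under the Riemann hypothesis and the GUE conjecture we show that the two limiting distributions coincide.

## 1. Introduction

### 1.1 The problem and earlier results

Grover, Mezzadri and Simm [GMS], following Simm and Wei [SW], compute integer moments of derivatives of CUE characteristic polynomials inside the unit disc. They match these with moments of $\zeta^{(k)}(\frac12+\delta+it)$ in the iterated limit $T\to\infty$, $\delta\to0$, in general under the Lindelöf hypothesis. A main aim of this programme, explained in [SW], is to locate the zeros of the derivatives through Jensen's formula. That requires the *logarithmic* moment, uniformly down to $\delta\asymp1/\log T$. We obtain it here.

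Fix $k\ge1$. Write $\beta_k+i\gamma_k$ for the zeros of $\zeta^{(k)}$, counted with multiplicity. Let $N_k(T)$ count those with $0<\gamma_k\le T$, and let $N_k(\sigma,T)$ count those that also have $\beta_k>\sigma$. Berndt [Be] and Levinson and Montgomery [LM] proved, respectively,
$$N_k(T)=\frac T{2\pi}\log\frac{T}{4\pi e}+O(\log T),\qquad 2\pi\sum_{0<\gamma_k\le T}\big(\beta_k-\tfrac12\big)=kT\log\log T+O(T). \tag{1.1}$$
Let $m_k^-(a)$ and $m_k^+(a)$ be the lower and upper limits, as $T\to\infty$, of
$$\frac1{N_k(T)}\#\Big\{0<\gamma_k\le T:\ \beta_k\le\frac12+\frac a{\log T}\Big\}.$$

Soundararajan [Sou] conjectured that $m_1^-=m_1^+=m$, that $m$ is continuous and positive for $a>0$, and that $m(a)\to1$ as $a\to\infty$. The last assertion says that almost all zeros of $\zeta'$ lie at most $O(1/\log T)$ to the right of the critical line, although by (1.1) their mean displacement is larger by a factor $\log\log T$.

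To my knowledge, the best earlier results are these.

- Levinson and Montgomery [LM] showed that the number of zeros with $0<\gamma_k\le T$ and $|\beta_k-\frac12|>\delta$ is $O(\delta^{-1}T\log\log T)$. This is trivial for $\delta=a/\log T$.
- Conrey and Ghosh [CG] and Guo [G2] showed that for every $a$ a positive proportion of the zeros of $\zeta'$ lie to the right of $\frac12+a/\log T$.
- Soundararajan [Sou] proved $m_1^-(a)>0$ for $a>2.6$ under the Riemann hypothesis (RH). Zhang [Z] proved unconditionally that a positive proportion of the zeros of $\zeta'$ are within $O(1/\log T)$ of the line. The behaviour for small $a$ is tied to small gaps between zeros of $\zeta$; see [Fe, Ra].
- Guo [G1] found the value distribution of $(\zeta'/\zeta)(\frac12+\delta+it)$ for $\delta\ge(\log T)^{-1/6+\varepsilon}$. Lester [Le] proved that it is asymptotically Gaussian whenever $\delta\to0$ and $\delta\log T\to\infty$.
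- For the CUE, Mezzadri [Me] computed the density of critical points at a fixed distance from the unit circle (see also [SW]) and inferred from it the law $1-1/a$. Dueñez, Farmer, Froehlich, Hughes, Mezzadri and Phan [DFFHMP, §3] list as unsolved the problem of showing that the microscopic limiting distribution has total mass one.

My account of [CG] and [G2] follows [DFFHMP]. For $k=1$, I claim no novelty in the range of $\delta$ covered by [G1].

### 1.2 New results

Implied constants may depend on $k$ and on $\varepsilon\in(0,\frac12)$. Only Theorem 5 is conditional.

**Theorem 1.** *Uniformly for large $T$ and $1/\log T\le\delta\le1$,*
$$N_k\big(\tfrac12+\delta,T\big)=\frac{kT}{2\pi\delta}\bigg\{1+O\bigg(\Big(\delta+\frac1{\delta\log T}\Big)^{1/2-\varepsilon}\bigg)\bigg\}.$$

This is an asymptotic formula whenever $\delta\to0$ and $\delta\log T\to\infty$, however slowly.

**Corollary 2.** *(i) For $a\ge1$,*
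$$m_k^\pm(a)=1-\frac ka+O(a^{-3/2+\varepsilon}).$$
*In particular $m_1^\pm(a)\to1$, as Soundararajan conjectured.*

*(ii) Uniformly for $\delta>0$, the number of zeros with $0<\gamma_k\le T$ and $|\beta_k-\frac12|>\delta$ is $O(T/\delta)$.*

By Theorem 1, the bound in (ii) is best possible.

Let $B_k$ be the Bell polynomial, defined by $f^{(k)}/f=B_k(h,h',\dots,h^{(k-1)})$ with $h=f'/f$. It has degree $k$, and $B_k(z)-z_k$ depends only on $z_1,\dots,z_{k-1}$. Let $W_1,W_2,\dots$ be centred, jointly Gaussian complex variables with
$$\mathbb E W_iW_j=0,\qquad \mathbb E W_i\overline{W_j}=\Sigma_{ij}:=\int_0^\infty x^{i+j-1}e^{-2x}dx=\frac{(i+j-1)!}{2^{i+j}}.$$
Each finite section of $\Sigma$ is a Gram matrix of linearly independent functions, so it is positive definite. Put
$$\kappa_k=\mathbb E\log|B_k(W_1,\dots,W_k)|.$$
For example, $\kappa_1=-\log2-\gamma_0/2$, where $\gamma_0$ is Euler's constant.

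**Theorem 3.** *Uniformly for large $T$ and $1/\log T\le\delta\le1$,*
$$\frac1T\int_T^{2T}\log\big|\zeta^{(k)}(\tfrac12+\delta+it)\big|\,dt=k\log\frac1\delta+\kappa_k+O\bigg(\Big(\delta+\frac1{\delta\log T}\Big)^{1-\varepsilon}\bigg).$$

Next let $D_N(z)=\det(1-zU^{-1})$, where $U$ is Haar distributed in $\mathrm U(N)$. Let $\mu_{k,N}$ be the law of $-N\log|z|$, where $z$ is a uniformly chosen zero of $D_N^{(k)}$.

**Theorem 4.** *Uniformly for large $N$ and $1\le a\le\sqrt N$,*
$$\mu_{k,N}((a,\infty))=\frac ka+O(a^{-3/2+\varepsilon}).$$
*As $N\to\infty$, the measures $\mu_{k,N}$ converge weakly to a probability measure $\mu_k$, which satisfies the same estimate for all $a\ge1$.*

The law of $N(1-|z|)$ then has the same limit, so the case $k=1$ solves the problem of [DFFHMP].

By the *GUE conjecture* we mean the following statement. For $t$ uniform in $[0,T]$, the point process $\{(\gamma-t)\frac{\log T}{2\pi}:\zeta(\frac12+i\gamma)=0\}$, with multiplicities, converges in law to the sine process.

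**Theorem 5.** *Assume RH and the GUE conjecture. Then the empirical distribution of $(\beta_k-\frac12)\log T$, for $0<\gamma_k\le T$, converges weakly to $\mu_k$. Moreover $m_1^-(a)=m_1^+(a)=\mu_1((-\infty,a])$, and this function is continuous, zero for $a\le0$, and positive for $a>0$.*

### 1.3 The idea

A Gaussian limit theorem does not determine a logarithmic mean. At $\delta=a/\log T$ it leaves an exceptional set of $t$ whose density does not tend to zero with $T$. On that set $\zeta^{(k)}/\zeta$ could be extremely small.

We rule this out by moving to the right through the scales $\delta,2\delta,4\delta,\dots$ until the suitably normalised function is no longer small. If this takes $j$ steps, a Harnack-type inequality bounds the logarithm at the original scale by about $C^j$. But then any fixed number of Taylor coefficients are simultaneously small at step $j/2$, where the Gaussian approximation is accurate. That event has probability $O(2^{-nj})$ for every $n$, which beats $C^j$.

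This stopping argument, in §2.3, is the new ingredient. The Gaussian approximation follows the scheme of [Le]. The use of a mollifier with a convexity theorem is classical in zero-density theory. Logarithmic moments are combined with distribution estimates for fixed $\sigma$ in, for example, [LLR].

## 2. A general theorem on logarithmic means

### 2.1 Statement

Let $L$ be a large parameter; it will be $\log T$ or $N$. Put
$$\eta=\eta(\delta)=\Big(\delta+\frac1{\delta L}\Big)^{1/2},\qquad\lambda=\log^2(1/\eta).$$
Then
$$\delta\le\eta^2,\qquad \delta L\ge\eta^{-2},\qquad L\ge\eta^{-4}.\tag{2.1}$$
A quantity is *negligible* if it is $O_n(\eta^n)$ for every $n$. An example is $e^{-c\lambda}$. The letters $c,C$ denote positive constants, independent of $L$ and $\delta$, that may change from line to line.

Fix $\Delta\ge2$. Let $G$ be a random holomorphic function on $\{0<\Re s<4\Delta,\ |\Im s|<2\Delta\}$. For $1/L\le\delta\le2\Delta$ define
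$$X_\delta(w)=\delta^kG(\delta-\delta w),\qquad|w|<1.$$
For a function $F$ on the unit disc, write $\|F\|_*=\max_{|w|\le3/4}|F(w)|$. We make four assumptions.

**(H1)** For $\delta\le1$ and every Borel function $\Psi\ge0$,
$$\mathbb E\Psi(X_\delta(0))\le4\int_{-1/4}^{1/4}\mathbb E\Psi(X_\delta(iv))\,dv.$$

**(H2)** $\mathbb E\|X_\delta\|_*^{1/k}\le C$ for $1/L\le\delta\le2\Delta$.

**(H3)** For $\Delta\le\delta\le2\Delta$ we always have $\max_{|w|\le2/3}|X_\delta(w)|\ge e^{-K}$. The number $K\ge1$ is deterministic and may depend on $L$.

**(H4)** For each fixed $d\ge k$, whenever $\eta$ is small enough in terms of $d$, there exist:

- random vectors $Z,\widetilde Z\in\mathbb C^d$, with $Z$ on the same probability space as $G$;
- deterministic polynomials $R_0=B_k,R_1,\dots,R_{d-k}$ of degree at most $k$ with bounded coefficients, such that $R_m(z)-z_{k+m}$ depends only on $z_1,\dots,z_{k+m-1}$.

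For $\xi\in\mathbb C^d$ put $Y=\Re\sum_j\bar\xi_jZ_j$ and $\widetilde Y=\Re\sum_j\bar\xi_j\widetilde Z_j$. Let $\phi(\xi)=\mathbb E\exp(i\Re\sum_j\bar\xi_jW_j)$ be the characteristic function of $W=(W_1,\dots,W_d)$. We require the following, with constants depending on $d$.

- **(a)** Outside an event of probability $O(e^{-c\lambda})$, we have $X_\delta^{(m)}(0)=R_m(Z)+O(e^{-c\lambda})$ for $0\le m\le d-k$.
- **(b)** $|\mathbb EY^\ell-\mathbb E\widetilde Y^\ell|\le(C|\xi|)^\ell e^{-L/2}$ for integers $1\le\ell\le1/(3\eta^2\lambda)$.
- **(c)** $\mathbb E\widetilde Y^{2\ell}\le(C\ell|\xi|^2)^\ell$ for all integers $\ell\ge1$.
- **(d)** $\mathbb Ee^{i\widetilde Y}=\phi(\xi)\exp(O(\eta^2|\xi|^2))$ for $|\xi|\le1/\eta$.

**Theorem 6.** *Assume (H1)–(H4). Uniformly for $1/L\le\delta\le1$,*
$$\big\|\log|X_\delta(0)|\big\|_p\ll_p1+K\delta^2\qquad(1\le p<\infty),\tag{2.2}$$
$$\mathbb E\log|X_\delta(0)|=\kappa_k+O\big((1+K\delta^2)\,\eta^{2-\varepsilon}\big).\tag{2.3}$$

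### 2.2 Consequences of the Gaussian approximation

**Lemma 7.** *In the setting of (H4), $\mathbb P(|Z|>\lambda)$ is negligible. Fix $0<\varepsilon<1$. Let $f$ be a smooth function on $\mathbb C^d=\mathbb R^{2d}$, supported in $|z|\le2\lambda$, whose partial derivatives of each order $n\ge0$ are $O_n(\lambda\eta^{-(1-\varepsilon)n})$. Then, up to a negligible error,*
$$\mathbb Ef(Z)=\mathbb Ef(W)+O\Big(\eta^2\int_{\mathbb C^d}|f|\Big).$$

*Proof.* Take $|\xi|=1$ and $\ell=\lfloor\lambda\rfloor$. By (b) and (c), $\mathbb EY^{2\ell}\le(C\lambda)^\ell$. Hence $\mathbb P(|Y|>\lambda/\sqrt{2d})\le(C/\lambda)^\ell$. Applying this to each real coordinate gives the first claim.

Now let $m=\lfloor1/(6\eta^2\lambda)\rfloor$ and $|\xi|\le1/(\eta\lambda)$. Taylor's formula, (b) and (c) give
$$|\mathbb Ee^{iY}-\mathbb Ee^{i\widetilde Y}|\le\sum_{\ell\le2m}\frac{|\mathbb EY^\ell-\mathbb E\widetilde Y^\ell|}{\ell!}+\frac{2\,\mathbb E\widetilde Y^{2m}}{(2m)!}\le e^{C|\xi|-L/2}+2\Big(\frac{C|\xi|^2}m\Big)^m.$$
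This is negligible, by (2.1) and because $|\xi|^2/m\ll1/\lambda$. Since $\phi(\xi)\le e^{-c|\xi|^2}$, (d) now yields, up to a negligible error,
$$\mathbb Ee^{iY}=\phi(\xi)+O(\eta^2e^{-c|\xi|^2})\qquad(|\xi|\le1/(\eta\lambda)).$$

By Fourier inversion,
$$\mathbb Ef(Z)-\mathbb Ef(W)=(2\pi)^{-2d}\int\hat f(\xi)\big(\mathbb Ee^{iY}-\phi(\xi)\big)\,d\xi.$$
For $|\xi|\le1/(\eta\lambda)$ use $|\hat f|\le\int|f|\ll\lambda^{2d+1}$. For larger $\xi$, integration by parts gives $|\hat f(\xi)|\ll_n\lambda^{2d+1}(\eta^{1-\varepsilon}|\xi|)^{-n}$. These $\xi$ contribute $O_n(\lambda\eta^{-2d}(\eta^\varepsilon\lambda)^n)$ for every $n>2d$, which is negligible. ∎

Fix a smooth function $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

**Lemma 8.** *Fix an integer $q\ge1$ and $0<\varepsilon<1$. For $1/L\le\delta\le2\Delta$ and $\rho\ge\eta^{1-\varepsilon}$,*
$$\mathbb P\big(|X_\delta^{(m)}(0)|\le\rho\ \text{ for }0\le m<q\big)\ll_{q,\varepsilon}\rho^{2q}.$$

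*Proof.* We may assume that $\rho$ is small, and hence that $\eta$ is small. Take $d=k+q-1$ and
$$f(z)=\chi(|z|/\lambda)\prod_{m<q}\chi\big(|R_m(z)|/(2\rho)\big).$$
By (a) and Lemma 7, the probability is at most $\mathbb Ef(Z)$ plus a negligible term. The derivatives of $f$ of order $n$ are $O_n((\lambda^k/\rho)^n)$, so Lemma 7 applies with $\varepsilon/2$.

Given the earlier coordinates, the condition $|R_m(z)|\le4\rho$ confines $z_{k+m}$ to a disc of radius $4\rho$. Integrating in the order $z_d,\dots,z_1$ gives $\int|f|\ll\lambda^{2k-2}\rho^{2q}$. Each $W_j$ has bounded conditional density given the earlier coordinates, so the same integration gives $\mathbb Ef(W)\ll\rho^{2q}$. Since $\eta^2\lambda^{2k-2}\ll1$, the lemma follows. ∎

### 2.3 The stopping argument

We need a standard fact from potential theory.

**Lemma 9.** *Let $F\not\equiv0$ be holomorphic in the unit disc, with $\|F\|_*\le e^A$ and $\max_{|w|\le2/3}|F|\ge e^{-b}$. For every line segment $I\subset\{|w|\le2/3\}$ and $1\le p<\infty$,*
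$$\Big(\int_I(A-\log|F(w)|)^p\,|dw|\Big)^{1/p}\ll_pA+b.$$

*Proof.* Put $r=3/4$. By the Poisson–Jensen formula, for $|w|<r$,
$$A-\log|F(w)|=H(w)+\sum_\alpha g(w,\alpha).$$
Here $H\ge0$ is harmonic, $\alpha$ runs over the zeros of $F$ in $|w|<r$, and
$$g(w,\alpha)=\frac12\log\Big(1+\frac{(r^2-|w|^2)(r^2-|\alpha|^2)}{r^2|w-\alpha|^2}\Big).$$
Choose $|w_0|\le2/3$ with $|F(w_0)|\ge e^{-b}$. Harnack's inequality gives $H\ll H(w_0)$ on $I$.

The formula for $g$ gives $g(w_0,\alpha)\gg r-|\alpha|$. It also shows that the $p$-norm of $g(\cdot,\alpha)$ on $I$ is $O_p(r-|\alpha|)$. Indeed, for $|\alpha|\ge0.7$ this holds pointwise, and for $|\alpha|<0.7$ it follows from the integrability of powers of the logarithm.

By Minkowski's inequality, the norm in the lemma is therefore $\ll_p H(w_0)+\sum_\alpha g(w_0,\alpha)\le A+b$. ∎

*Proof of (2.2).* By (H3), $G\not\equiv0$. Let $\delta_j=2^j\delta$, and choose $J$ with $\Delta\le\delta_J<2\Delta$. For $0\le j\le J$ put
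$$A_j=\max\big(0,\log\|X_{\delta_j}\|_*\big),\qquad b_j=\max\Big(0,-\log\max_{|w|\le2/3}|X_{\delta_j}(w)|\Big).$$
By (H2), $\|A_j\|_p\ll_p1$ for every $p$. By (H3), $b_J\le K$.

From the definition of $X_\delta$,
$$X_{\delta_j}(w)=2^{-k}X_{\delta_{j+1}}\Big(\frac{1+w}2\Big).$$
Lemma 9 with $p=1$ gives a point of the real segment $[\frac14,\frac12]$ at which $\log|X_{\delta_{j+1}}|\ge-C(A_{j+1}+b_{j+1})$. This point is $(1+w)/2$ for some $w\in[-\frac12,0]$. Hence there is a constant $C_1\ge2$, depending only on $k$, such that
$$b_j\le C_1(1+A_{j+1}+b_{j+1}).\tag{2.4}$$

Let $j^*$ be the least $j<J$ with $b_j\le j$, and put $j^*=J$ if there is none. Iterating (2.4) shows that, on the event $j^*=j$,
$$b_0\le C_1^j\Big(2j+\sum_{i=1}^jA_i+K\mathbf 1_{j=J}\Big).\tag{2.5}$$

Let $1\le j\le J$ and $i=\lfloor j/2\rfloor$. If $j^*=j$, then $b_i>i$. By Cauchy's estimates, this implies $|X_{\delta_i}^{(m)}(0)|\ll_qe^{-i}$ for all $m<q$. Also, since $\delta_j<2\Delta$ and $\delta L\ge1$,
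$$\eta(\delta_i)^2=\delta_i+\frac1{\delta_iL}\le2\Delta\,2^{i-j}+2^{-i}\ll2^{-j/2}.$$
We may therefore apply Lemma 8 at scale $\delta_i$, with $\varepsilon=\frac12$ and $\rho=C_q2^{-j/8}$ for a large constant $C_q$. This gives
$$\mathbb P(j^*=j)\ll_q2^{-qj/4}\qquad\text{for every }q.\tag{2.6}$$

Choose $q$ with $2^{q/(8p)}\ge4C_1$. By (2.5), (2.6) and the Cauchy–Schwarz inequality,
$$\|b_0\|_p\ll_p\sum_{j=0}^JC_1^j\,(j+K\mathbf 1_{j=J})\,\mathbb P(j^*=j)^{1/(2p)}\ll_p1+K4^{-J}\ll1+K\delta^2.$$
Finally, apply (H1), and then Lemma 9 on the segment $\{iv:|v|\le\frac14\}$. We get $\|\log|X_\delta(0)|\|_p\ll_p\|A_0\|_p+\|b_0\|_p$, which proves (2.2). ∎

### 2.4 Proof of (2.3)

By (2.2) we may assume that $\eta$ is small. Take $d=k$ and $\rho=\eta^{1-\varepsilon}$.

Fix a smooth real function $\mathcal L$ on $\mathbb C$ with $\mathcal L(u)=\log|u|$ for $|u|\ge1$, and put $\mathcal L_\rho(u)=\log\rho+\mathcal L(u/\rho)$. Then $\mathcal L_\rho(u)=\log|u|$ for $|u|\ge\rho$, and the derivatives of $\mathcal L_\rho$ of order $n\ge1$ are $O_n(\rho^{-n})$. Let
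$$f(z)=\chi(|z|/\lambda)\,\mathcal L_\rho(B_k(z)).$$
Its derivatives of order $n\ge0$ are $O_n(\lambda(\lambda^k/\rho)^n)$. So Lemma 7 gives
$$\mathbb Ef(Z)=\mathbb Ef(W)+O(\eta^2\lambda^{2k+1}).$$

Let $\mathcal B$ be the union of the exceptional event in (a) and the events $|Z|>\lambda$ and $|X_\delta(0)|\le\rho$. By Lemmas 7 and 8, $\mathbb P(\mathcal B)\ll\rho^2$. Outside $\mathcal B$,
$$\log|X_\delta(0)|=\mathcal L_\rho(X_\delta(0))=f(Z)+O(e^{-c\lambda}/\rho).$$
On $\mathcal B$ we use $f\ll\lambda$, Hölder's inequality and (2.2). We obtain
$$\mathbb E\log|X_\delta(0)|=\mathbb Ef(Z)+O_p\big((1+K\delta^2)\rho^{2-2/p}\big).$$

The variable $B_k(W)$ has a bounded density and finite moments of all orders. So the same argument gives $\kappa_k=\mathbb Ef(W)+O_p(\rho^{2-2/p})$. Taking $p$ large and renaming $\varepsilon$ completes the proof of Theorem 6. ∎

## 3. The hypotheses hold for the zeta function

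### 3.1 A mollifier

Let $L=\log T$, let $\tau$ be uniform in $[T,2T]$, and let $y=(2T)^{1/8}$. With $\mu(n)$ the Möbius function, put
$$M_v(s)=\sum_{n\le v}\frac{\mu(n)}{n^s}\frac{\log(v/n)}{\log v},\qquad M=2M_{y^2}-M_y.$$
The coefficients of $M$ have modulus at most $1$, and they equal $\mu(n)$ for $n\le y$.

Our one substantial arithmetic input is Levinson's mollified mean value. For $v\in\{y,y^2\}$ and complex $|\alpha|\le1/L$,
$$\int_{3T/4}^{3T}\big|\zeta(\tfrac12+\alpha+it)M_v(\tfrac12+it)\big|^2dt\ll T.$$
This is contained in [Y, Lemma 3], with $P(x)=x$, $\beta=\bar\alpha$, and $2T$ in place of $T$. By Cauchy's formula in $\alpha$, for each fixed $j\ge0$,
$$\int_{3T/4}^{3T}\big|(\zeta^{(j)}M)(\tfrac12+it)\big|^2dt\ll TL^{2j}.\tag{3.1}$$

Choose $\Delta\ge2$, depending only on $k$, such that $|\zeta^{(k)}(s)|\ge\frac12(\log2)^k2^{-\Re s}$ for $\Re s\ge\Delta$. In this half-plane we also have $|M(s)|\ge2-\zeta(2)$. Define
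$$G(s)=(-1)^k(\zeta^{(k)}M)(\tfrac12+i\tau+s).$$
Then **(H3)** holds with $K=O(1)$. Hypothesis **(H1)** holds because, for each $t\in[T,2T]$, the set of $v\in[-\frac14,\frac14]$ with $t+\delta v\in[T,2T]$ has measure at least $\frac14$.

### 3.2 Approximation by Dirichlet polynomials

Let $\Lambda_j=\mu*\log^j$, so that $(-1)^j\zeta^{(j)}/\zeta=\sum\Lambda_j(n)n^{-s}$ for $\Re s>1$, and $\Lambda_1=\Lambda$. We have $0\le\Lambda_j(n)\le(\log n)^j\le j!\,u^{-j}n^u$ for $u>0$. Hence
$$\sum_n\frac{\Lambda_j(n)^2}{n^{1+2u}}\ll u^{-j}\Big|\frac{\zeta^{(j)}}\zeta(1+u)\Big|\ll u^{-2j}\qquad(0<u\le4\Delta).\tag{3.2}$$
Put
$$P_j(s)=\sum_{n\le y}\Lambda_j(n)n^{-s},\qquad\mathcal E_j=(-1)^j\zeta^{(j)}M-P_j.$$
Thus $P_0=1$, and the Dirichlet coefficients of $\mathcal E_j$ vanish for $n\le y$. We shall use the mean value theorem in the form $\mathbb E|\sum_{n\le T}a_nn^{-i\tau}|^2\ll\sum|a_n|^2$.

**Lemma 10.** *For fixed $j\ge0$, $0\le u\le4\Delta$ and $|v|\le2\Delta$,*
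$$\mathbb E\big|\mathcal E_j(\tfrac12+u+iv+i\tau)\big|^2\ll L^{2j}e^{-cuL}.$$

*Proof.* With $s=\frac12+u+it$, let
$$\mathcal I(u)=\int_{T-3\Delta}^{2T+3\Delta}\int_{-\infty}^\infty\Big|\Big(\frac{s-1}{s+1}\Big)^{j+1}\mathcal E_j(s)\,e^{(s-ir)^2}\Big|^2dt\,dr.$$
The rational factor removes the pole at $s=1$. So, for complex $u$ with $0\le\Re u\le4\Delta$, the expression inside the modulus is a bounded holomorphic function of $u$ with values in the Hilbert space of square-integrable functions of $(t,r)$. Its norm depends only on $\Re u$. By the three lines theorem, $\log\mathcal I$ is convex on $[0,4\Delta]$.

At $u=0$, the range $t\notin[3T/4,3T]$ contributes $O(1)$, by the Gaussian factor and the polynomial growth of $\mathcal E_j$. In the remaining range, use (3.1), the mean value theorem, and (3.2) with $u=1/L$. This gives $\mathcal I(0)\ll TL^{2j}$.

At $u=4\Delta$, the Dirichlet series gives $\mathcal E_j\ll1/y$, so $\mathcal I(4\Delta)\ll T/y^2$. Hence $\mathcal I(u)\ll TL^{2j}y^{-u/(2\Delta)}$. The expectation in the lemma is $O(\mathcal I(u)/T)$. ∎

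For any random holomorphic function $F$ on the unit disc, Cauchy's formula gives
$$\mathbb E\|F\|_*^2\ll\sup_{|w|=7/8}\mathbb E|F(w)|^2.\tag{3.3}$$
Write $s_w=\frac12+i\tau+\delta-\delta w$. For $|w|\le7/8$ we have $\delta/8\le\Re s_w-\frac12\le2\delta$. So Lemma 10, (3.2) and (3.3) give, for $1/L\le\delta\le2\Delta$,
$$\mathbb E\|\delta^j\mathcal E_j(s_w)\|_*^2\ll e^{-c\delta L},\qquad\mathbb E\|\delta^jP_j(s_w)\|_*^2\ll1.\tag{3.4}$$
Here the factor $(\delta L)^{2j}$ has been absorbed by decreasing $c$. Since $X_\delta(w)=\delta^k(P_k+\mathcal E_k)(s_w)$, this proves **(H2)**.

### 3.3 Verification of (H4)

Let $\eta$ be small and put $x=e^{\lambda/\delta}$. By (2.1), $\log x\le\lambda\eta^2L$, so $x\le y$. Define
$$h_0(w)=\delta\sum_{n\le x}\frac{\Lambda(n)}{n^{s_w}},\qquad Z_j=h_0^{(j-1)}(0)=\delta^j\sum_{n\le x}\frac{\Lambda(n)(\log n)^{j-1}}{n^{1/2+\delta}}\,n^{-i\tau}.$$
Let $\theta$ be a random completely multiplicative function whose values at the primes are independent and uniform on the unit circle. Define $\widetilde Z_j$ by replacing $n^{-i\tau}$ with $\theta(n)$. Define $R_m$ by the formal identity
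$$\Big(\frac d{dw}\Big)^mB_k(h,\dots,h^{(k-1)})=R_m(h,\dots,h^{(k+m-1)}).$$
These polynomials have the required form.

**(a)** Put $\omega(w)=(\zeta M)(s_w)$ and $h(w)=-\delta(\zeta'/\zeta)(s_w)$. Then
$$\omega=1+\mathcal E_0(s_w),\qquad\omega h=\delta(P_1+\mathcal E_1)(s_w),\qquad X_\delta=\omega\,B_k(h,\dots,h^{(k-1)}).$$
By (3.2) and (3.3), $\mathbb E\|h_0\|_*^2\ll1$ and
$$\mathbb E\|\delta P_1(s_w)-h_0\|_*^2\ll\delta^2\sum_{n>x}\frac{\Lambda(n)^2}{n^{1+\delta/4}}\ll x^{-\delta/8}=e^{-\lambda/8}.$$
Together with (3.4) and (2.1), this gives
$$\mathbb E\|\omega-1\|_*^2+\mathbb E\|\omega h-h_0\|_*^2\ll e^{-\lambda/8}.$$
Put $\nu=e^{-\lambda/32}$. By Markov's inequality, outside an event of probability $O(e^{-c\lambda})$,
$$\|\omega-1\|_*\le\nu,\qquad\|\omega h-h_0\|_*\le\nu,\qquad\|h_0\|_*\le\nu^{-1/(2k)}.$$
When these bounds hold, $\omega$ has no zero in $|w|\le3/4$. So $h$ is holomorphic there and $\|h-h_0\|_*\ll\nu^{1-1/(2k)}$. Since $B_k$ has degree $k$, Cauchy's estimates give
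$$X_\delta=B_k(h_0,\dots,h_0^{(k-1)})+O(\nu^{1/2})\qquad(|w|\le\tfrac12).$$
Differentiating at $0$ by Cauchy's formula proves (a).

**(b)** We have $Y=\Re\sum_{n\le x}a_nn^{-i\tau}$ and $\widetilde Y=\Re\sum_{n\le x}a_n\theta(n)$, where
$$a_n\ll|\xi|\,\delta\,\Lambda(n)\,n^{-1/2-\delta/2}.\tag{3.5}$$
In particular $\sum|a_n|\le C|\xi|\sqrt x$.

Expand $Y^\ell$ as a linear combination of terms $(n_1/n_2)^{i\tau}$ with $n_1,n_2\le x^\ell$. The absolute values of the coefficients sum to at most $(\sum|a_n|)^\ell$. The terms with $n_1=n_2$ give exactly $\mathbb E\widetilde Y^\ell$. For the other terms, $|\mathbb E(n_1/n_2)^{i\tau}|\le2x^\ell/T$. Hence
$$|\mathbb EY^\ell-\mathbb E\widetilde Y^\ell|\le(C|\xi|)^\ell x^{3\ell/2}e^{-L}.$$
For $\ell\le1/(3\eta^2\lambda)$ we have $x^{3\ell/2}\le\exp(1/(2\eta^2\delta))\le e^{L/2}$. This proves (b).

**(c)** Group the powers of each prime to write $\widetilde Y=\sum_pY_p$. The $Y_p$ are independent and centred. By (3.5), $|Y_p|\ll|\xi|c_p$, where $c_p=\delta(\log p)p^{-1/2-\delta/2}$. By (3.2), $\sum c_p^2\ll1$. Hoeffding's inequality gives $\mathbb P(|\widetilde Y|>t|\xi|)\le2e^{-ct^2}$, and (c) follows.

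**(d)** For $|\xi|\le1/\eta$ we have $|Y_p|\ll|\xi|\delta\le\eta$. Also $\sum c_p^3\ll\delta^3$. Therefore
$$\mathbb Ee^{i\widetilde Y}=\prod_p\exp\big(-\tfrac12\mathbb EY_p^2+O(|\xi|^3c_p^3)\big)=\exp\big(-\tfrac12\mathbb E\widetilde Y^2+O(\eta^2|\xi|^2)\big).$$
It remains to compare covariances. We have $\mathbb E\widetilde Z_i\widetilde Z_j=0$ and
$$\mathbb E\widetilde Z_i\overline{\widetilde Z_j}=\delta^{i+j}\sum_{n\le x}\frac{\Lambda(n)^2(\log n)^{i+j-2}}{n^{1+2\delta}}.$$
Extending the sum to all $n$ changes the right side by $O(e^{-\lambda})$, by (3.2). Replacing $\Lambda(n)^2$ with $\Lambda(n)\log n$ affects only proper prime powers, and changes it by $O(\delta^2)$. Finally, the simple pole of $\zeta'/\zeta$ at $1$ gives
$$\sum_n\frac{\Lambda(n)(\log n)^{i+j-1}}{n^{1+2\delta}}=\frac{(i+j-1)!}{(2\delta)^{i+j}}+O(1).$$
So the covariance is $\Sigma_{ij}+O(\eta^2)$, which proves (d).

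## 4. Proofs of Theorems 1 and 3 and Corollary 2

Let $F$ be one of the functions $\zeta$, $M$ and $(-1)^k(\log2)^{-k}2^s\zeta^{(k)}(s)$. Each is $1+O((2/3)^{\Re s})$ for large $\Re s$, and each is $O(T^C)$ for $\Re s\ge0$ and $\Im s\asymp T$. Littlewood's lemma and the usual bound for the argument [Ti, §§9.4, 9.9] give, uniformly for $\frac12\le\sigma\le2$,
$$2\pi\sum_{\substack{F(\beta+i\gamma)=0\\ T<\gamma\le2T}}(\beta-\sigma)^+=\int_T^{2T}\log|F(\sigma+it)|\,dt+O(L).\tag{4.1}$$

*Proof of Theorem 3.* Recall that $s_0=\frac12+\delta+i\tau$. By (4.1), both $\mathbb E\log|\zeta(s_0)|$ and $\mathbb E\log|M(s_0)|$ are at least $-CL/T$. By (3.4), their sum satisfies
$$\mathbb E\log|1+\mathcal E_0(s_0)|\le\mathbb E|\mathcal E_0(s_0)|\ll e^{-c\delta L}\ll\eta^2.$$
Hence $\mathbb E\log|M(s_0)|=O(\eta^2)$. Now take expectations in
$$\log|\zeta^{(k)}(s_0)|=k\log\frac1\delta+\log|X_\delta(0)|-\log|M(s_0)|$$
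and apply (2.3) with $K=O(1)$. ∎

**Lemma 11.** *Let $n(u)$ be non-increasing, and suppose $S(u_1)-S(u_2)=\int_{u_1}^{u_2}n(u)\,du$. Let $0<h\le\frac12$. If $S(u)=k\log(1/u)+\mathrm{const}+O(h^2)$ on $[\delta/2,2\delta]$, then $n(\delta)=\frac k\delta(1+O(h))$.*

*Proof.* By monotonicity,
$$\frac{S(\delta)-S(\delta+h\delta)}{h\delta}\le n(\delta)\le\frac{S(\delta-h\delta)-S(\delta)}{h\delta}.$$
Both bounds equal $\frac k\delta(1+O(h))$. ∎

*Proof of Theorem 1.* Put
$$S(u)=\frac{2\pi}T\sum_{T<\gamma_k\le2T}(\beta_k-\tfrac12-u)^+,\qquad n(u)=\frac{2\pi}T\#\{T<\gamma_k\le2T:\ \beta_k>\tfrac12+u\}.$$
By (4.1) and Theorem 3, for $1/L\le u\le1$,
$$S(u)=k\log\frac1u+\kappa_k+\tfrac12\log2-k\log\log2+O\big(\eta(u)^{2-2\varepsilon}\big).\tag{4.2}$$

Suppose first that $\eta=\eta(\delta)$ is below a small constant. Lemma 11 with $h=\eta^{1-\varepsilon}$ gives $n(\delta)=\frac k\delta(1+O(\eta^{1-\varepsilon}))$. Apply this with $T/2,T/4,\dots$ in place of $T$, down to height $T/L^2$. In this range $\eta$ changes by a bounded factor. By (1.1), only $O(T/L)$ zeros remain below that height. Summing proves the theorem in this case.

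If $\eta\gg1$, the theorem asserts only that $N_k(\frac12+\delta,T)\ll T/\delta$. In this case either $\delta\ll1/L$ or $\delta\gg1$. For $\delta\ll1/L$ the bound follows from (1.1). For $\delta\gg1$ it follows by monotonicity from the case of a small fixed $\delta$. ∎

*Proof of Corollary 2.* For (i), take $\delta=a/L$ in Theorem 1 and use (1.1).

For (ii), the zeros with $\beta_k>\frac12+\delta$ are covered by Theorem 1, by (1.1) when $\delta<1/L$, and by the bound $\beta_k<\Delta$ when $\delta>1$. For the zeros on the left, (1.1) and (4.2) give
$$S(0)=S(1/L)+O(1)=k\log L+O(1).$$
The second formula in (1.1) gives $\frac{2\pi}T\sum_{T<\gamma_k\le2T}(\beta_k-\frac12)=k\log L+O(1)$. Subtracting,
$$\sum_{T<\gamma_k\le2T}(\tfrac12-\beta_k)^+\ll T.$$
Sum this over dyadic ranges. Each zero with $\beta_k<\frac12-\delta$ contributes more than $\delta$, so there are $O(T/\delta)$ of them. ∎

## 5. The circular unitary ensemble

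Write $D=D_N$ and $t_n=\operatorname{Tr}U^{-n}$. We use two facts from [DE, Theorem 2.1].

- $\mathbb Et_n\overline{t_m}=\min(n,N)\mathbf 1_{n=m}$.
- A mixed moment $\mathbb E\prod_n t_n^{a_n}\overline{t_n}^{\,b_n}$ with $\sum na_n\le N$ and $\sum nb_n\le N$ is unchanged when each $t_n$ is replaced by $\sqrt n\,\mathcal N_n$. Here the $\mathcal N_n$ are independent standard complex Gaussians.

### 5.1 The tail estimate

Take $L=N$, $\Delta=2$ and $G(s)=z^kD^{(k)}(z)/D(z)$ with $z=e^{-s}$. Rotation invariance gives **(H1)**.

For $2\le\delta\le4$, the image of $|w|\le2/3$ under $z=e^{-\delta+\delta w}$ lies in $e^{-8}\le|z|<1$ and contains a disc of some fixed radius $r_0<1$. The leading coefficient of $D^{(k)}$ has modulus at least $1$. By Cauchy's inequality, $|D^{(k)}|\ge r_0^N$ somewhere on that disc. Since $|D|\le2^N$ there, **(H3)** holds with $K=O(N)$.

Let $(n)_j=n(n-1)\cdots(n-j+1)$. With $z=e^{-\delta+\delta w}$, put
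$$V_j(w)=\delta^jz^j(\log D)^{(j)}(z)=-\delta^j\sum_{n\ge1}\frac{(n)_j}n\,t_nz^n.$$
Then $X_\delta=B_k(V_1,\dots,V_k)$. By (3.3),
$$\mathbb E\|V_j\|_*^2\ll\delta^{2j}\sum_nn^{2j-1}e^{-n\delta/4}\ll1.$$
Since $B_k$ has degree $k$, this gives **(H2)**.

For **(H4)**, note that $V_j'=V_{j+1}+j\delta V_j$. Hence $X_\delta^{(m)}=R_m(V_1,\dots,V_{k+m})$ for polynomials $R_m$ of the required form. Let $Z_j$ be the part of $V_j(0)$ with $n\le\lambda/\delta$. Define $\widetilde Z_j$ by replacing $t_n$ with $\sqrt n\,\mathcal N_n$ in $Z_j$.

- We have $\mathbb E|V_j(0)-Z_j|^2\ll e^{-\lambda}$. So outside an event of probability $O(e^{-c\lambda})$, both $|V_j(0)-Z_j|\le e^{-\lambda/4}$ and $|V_j(0)|\le e^{\lambda/(8k)}$ hold for all $j\le d$. This gives (a).
- For $\ell\le1/(3\eta^2\lambda)$ we have $\ell\lambda/\delta\le N$. So the moments in (b) agree exactly.
- The vector $\widetilde Z$ is centred Gaussian, with $\mathbb E\widetilde Z_i\widetilde Z_j=0$. Comparison with an integral gives
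$$\mathbb E\widetilde Z_i\overline{\widetilde Z_j}=\delta^{i+j}\sum_{n\le\lambda/\delta}\frac{(n)_i(n)_j}ne^{-2n\delta}=\Sigma_{ij}+O(\delta+e^{-\lambda}).$$
This gives (c) and (d).

Thus Theorem 6 applies, and $K\delta^2\ll1$ for $\delta\le2N^{-1/2}$. Since $\mathbb E\log|D(e^{-\delta})|=0$, we get in this range
$$S(\delta):=\mathbb E\log|D^{(k)}(e^{-\delta})|=k\log\frac1\delta+\kappa_k+O(\eta^{2-2\varepsilon}).$$

Let $n(u)$ be the expected number of zeros of $D^{(k)}$ in $|z|<e^{-u}$. Jensen's formula and rotation invariance give $S(u_1)-S(u_2)=\int_{u_1}^{u_2}n(u)\,du$. For $\delta=a/N$ with $a\le\sqrt N$ we have $\eta^2\asymp1/a$. So for large $a$, Lemma 11 gives
$$\mu_{k,N}((a,\infty))=\frac{n(a/N)}{N-k}=\frac ka+O(a^{-3/2+\varepsilon}).$$
For bounded $a$ this estimate is trivial. By the Gauss–Lucas theorem, the measures $\mu_{k,N}$ are supported on $[0,\infty)$. Hence they are tight.

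### 5.2 The limit

Let $\{v_j/2\pi\}$ be the sine process, and put
$$\Phi(u)=e^{-u/2}\lim_{R\to\infty}\prod_{|v_j|<R}\Big(1-\frac u{iv_j}\Big).$$
Chhaibi, Najnudel and Nikeghbali [CNN] proved that $\Phi_N(u)=D(e^{-u/N})/D(1)$ converges in law to $\Phi$, for the topology of locally uniform convergence on $\mathbb C$. With $z=e^{-u/N}$, it follows that
$$\Big(-\frac zN\Big)^k\frac{D^{(k)}(z)}{D(1)}=\prod_{j=0}^{k-1}\Big(\frac d{du}+\frac jN\Big)\Phi_N(u)\longrightarrow\Phi^{(k)}(u)$$
in the same sense. The limit is not identically zero, because $\Phi(0)=1$ and $\Phi$ has infinitely many zeros.

Fix a continuous, compactly supported $\psi\ge0$ with $\int\psi=1$ and $\psi(0)>0$. For $g\ge0$ and a holomorphic function $F$, put
$$\mathcal S_g(F)=2\pi\sum_{F(u)=0}g(\Re u)\,\psi(\Im u).$$
Define a measure $\mu_k$ on $\mathbb R$ by
$$\int g\,d\mu_k=\mathbb E\,\mathcal S_g(\Phi^{(k)}).\tag{5.1}$$

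Let $g\ge0$ be continuous and compactly supported, and write $\mathcal S_N=\mathcal S_g(u\mapsto D^{(k)}(e^{-u/N}))$. By Hurwitz's theorem, $\mathcal S_N\to\mathcal S_g(\Phi^{(k)})$ in law. By rotation invariance,
$$\mathbb E\mathcal S_N=\frac{N-k}N\int g\,d\mu_{k,N}.$$

To pass to expectations, we show that $\mathbb E\mathcal S_N^2\ll_g1$. Let $z_0=e^{-1/N}$. For a suitable fixed $r$, the sum $\mathcal S_N$ is at most a constant times the number of zeros of $D^{(k)}$ in $|z-z_0|\le r/N$. Jensen's formula on the disc of radius $2r/N$, followed by Cauchy's estimate, gives
$$\mathcal S_N\ll1+\big|\log|X_{1/N}(0)|\big|+\max_{|z-z_0|\le3r/N}\log\Big|\frac{D(z)}{D(z_0)}\Big|.$$
The second term has bounded second moment by (2.2).

For the third term, let $e_1,\dots,e_N$ be the eigenvalues of $U$. Apply the inequality $\log|1+x|\le\Re x+\frac12|x|^2$ with $x=(z-z_0)/(z_0-e_j)$, and use the identity
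$$\sum_j\frac{1-z_0^2}{|z_0-e_j|^2}=N-2z_0\,\Re\frac{D'}D(z_0).$$
This shows that the third term is $O(1+N^{-1}|(D'/D)(z_0)|)$. Its second moment is bounded, by the estimate for $V_1$ with $\delta=1/N$.

Hence $\int g\,d\mu_{k,N}\to\int g\,d\mu_k$. By tightness, $\mu_k$ is a probability measure and the convergence is weak. The tail estimate passes to the limit at continuity points, and then to all $a\ge1$ by right-continuity. This proves Theorem 4. ∎

## 6. Proof of Theorem 5

Assume RH and the GUE conjecture. Let $t$ be uniform in $[0,T]$ and let $L=\log T$. Under these hypotheses, Sodin [Sod, Corollary 2.3] proved that the completed zeta function at $\frac12+it+u/L$, divided by its value at $u=0$, converges in law to $e^{u/2}\Phi(u)$, locally uniformly in $u$. By Stirling's formula,
$$F_T(u):=\frac{\zeta(\frac12+it+u/L)}{\zeta(\frac12+it)}\longrightarrow\Phi(u)$$
in the same sense.

Let $\mu_k^T$ be the empirical distribution in the theorem, and let $g\ge0$ be continuous and compactly supported. Integrating over $t$ and using (1.1),
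$$\mathbb E\,\mathcal S_g(F_T^{(k)})=\frac{2\pi}{TL}\Big(\sum_{0<\gamma_k\le T}g\big((\beta_k-\tfrac12)L\big)+O(L)\Big)=\int g\,d\mu_k^T+o(1).$$
Hurwitz's theorem and Fatou's lemma now give $\liminf\int g\,d\mu_k^T\ge\int g\,d\mu_k$. Hence $\liminf\mu_k^T(\mathcal O)\ge\mu_k(\mathcal O)$ for every open set $\mathcal O$. By Theorem 4, $\mu_k$ is a probability measure. So the portmanteau theorem gives $\mu_k^T\to\mu_k$ weakly.

It remains to prove three properties of $\mu_1$. We use the following fact about the sine process [DHLM, Theorem 1.1]. Given the points outside a bounded interval $I$ and the number $n$ of points inside it, the inside points $v_1,\dots,v_n$ have a joint density on $I^n$ that is positive almost everywhere.

*No mass on $(-\infty,0]$.* Away from the zeros of $\Phi$,
$$\Re\frac{\Phi'}\Phi(u)=-\frac12+\sum_j\frac{\Re u}{|u-iv_j|^2}.$$
This is negative for $\Re u\le0$. The zeros of $\Phi$ are simple, so $\Phi'$ has no zeros in that closed half-plane.

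*No atom at any $a>0$.* Condition as above, with $n\ge3$. On the set where the $v_j$ are distinct, consider the smooth complex-valued map
$$(t,v_1,\dots,v_n)\mapsto(\Phi'/\Phi)(a+it).$$
Its partial derivative in $v_j$ is $i(a+i(t-v_j))^{-2}$. The arguments of the numbers $a+i(t-v_j)$ are distinct and lie in $(-\frac\pi2,\frac\pi2)$, so no three are congruent modulo $\frac\pi2$. Therefore these partial derivatives span $\mathbb C$ over $\mathbb R$.

The zero set of the map is thus a submanifold of dimension $n-1$, and its projection to $I^n$ has Lebesgue measure zero. Letting $I$ increase to $\mathbb R$, we see that almost surely $\Phi'$ has no zero with $\Re u=a$. By (5.1), $\mu_1(\{a\})=0$.

*Positive mass near $0$.* Take $I=(-1,1)$ and condition as above on an event where $n\ge2$, which has positive probability. Then $\Phi$ is a constant multiple of $H(u)\prod_{j\le n}(u-iv_j)$, where $H$ is determined by the outside points and $H(0)=1$.

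The derivative of $H(u)u^n$ has an isolated zero at $0$. By Hurwitz's theorem, $\Phi'$ has a zero in any given neighbourhood of $0$ once $v_1,\dots,v_n$ are small enough. This has positive conditional probability. Since $\psi(0)>0$, (5.1) gives $\mu_1((0,a])>0$ for every $a>0$.

Since $\mu_1$ has no atoms, weak convergence gives $m_1^\pm(a)=\mu_1((-\infty,a])$ for every $a$. This completes the proof. ∎
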